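\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{The free group detects amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Mul}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Cr}{C^*_r(\mathbb{F}_2)}
\newcommand{\LF}{L(\mathbb{F}_2)}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\numberwithin{equation}{section}

\begin{document}

\maketitle

\section{Introduction}

Amenability is a basic dividing line in the theory of operator algebras. By the work of Connes, of Choi and Effros, and of Effros and Lance (\cite{Connes}, \cite{ChoiEffros}, \cite{EffrosLance}), a von Neumann algebra is injective exactly when it is semidiscrete, and a C*-algebra is nuclear exactly when its bidual is injective. The first C*-algebra found on the other side of the line was the reduced C*-algebra $\Cr$ of the free group, whose tensor square was shown by Takesaki \cite{Takesaki64} to carry more than one C*-norm. Among groups, $\mathbb{F}_2$ does not account for all nonamenability as a subgroup, although Gaboriau and Lyons \cite{GL} proved that it does so in a measurable sense.

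In this paper we prove that Takesaki's example witnesses every failure of amenability, both for C*-algebras and for von Neumann algebras. In particular, the phrase ``for every C*-algebra $\B$'' in the definition of nuclearity can be replaced by ``for $\B=\Cr$''.

\begin{thm}\label{thm:main}
For a C*-algebra $\A$, the following conditions are equivalent:
\begin{enumerate}
\item $\A$ is nuclear.
\item $\A\otimes_{\max}\Cr=\A\otimes_{\min}\Cr$.
\item Every completely positive contraction from $\A$ to $\Cr$ is nuclear.
\end{enumerate}
\end{thm}

We were led to this statement by the uniqueness theorems of Ciuperca, Giordano, Ng and Niu \cite{CGNN}, which extend Hadwin's form \cite{Hadwin} of Voiculescu's theorem \cite{Voiculescu}. They involve the following notions.

\begin{df}
Let $\A$ be a C*-algebra and $\Mul$ a von Neumann algebra.
\begin{enumerate}
\item[(a)] Two *-homomorphisms $\phi,\psi:\A\to\Mul$ have the same W*-rank if $\mathrm{supp}\,\phi(a)\sim\mathrm{supp}\,\psi(a)$ in $\Mul$ for all $a\in\A_+$.
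\item[(b)] They are weak* approximately unitarily equivalent if each is a point-weak* limit of unitary conjugates of the other.
\item[(c)] The pair $(\A,\Mul)$ has uniqueness if {\rm (a)} always implies {\rm (b)}.
\end{enumerate}
\end{df}

\begin{thm}[\cite{CGNN}, Theorem 1.2]\label{thm:CGNN}
The pair $(\A,\Mul)$ has uniqueness whenever $\A$ is nuclear or $\Mul$ is semidiscrete.
\end{thm}

Two converses are proved in \cite{CGNN}. A properly infinite $\Mul$ which has uniqueness with every $\A$ is semidiscrete, and a separable $\A$ which has uniqueness with every $\Mul$ is nuclear. In both proofs the partner is built from the algebra being tested. Our next two results show that one fixed partner is enough. The first also says that injectivity can be tested on a single inclusion.

\begin{thm}\label{thm:inj}
For a von Neumann algebra $\Mul$, the following conditions are equivalent:
\begin{enumerate}
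\item $\Mul$ is injective.
\item Every unital completely positive map $\Cr\to\Mul$ extends to a completely positive map $\BB(\ell^2\mathbb{F}_2)\to\Mul$.
\item Every unital completely positive map $\Cr\to\Mul$ is weakly nuclear.
\item For any commuting normal representations of $\Mul$ and $\LF$, the product representation is continuous for the minimal C*-norm.
\end{enumerate}
If $\Mul$ is properly infinite, they are also equivalent to:
\begin{enumerate}
\item[(5)] Any two unital *-homomorphisms $\Cr\to\Mul$ are weak* approximately unitarily equivalent.
\end{enumerate}
\end{thm}

Condition (4) says that every $\Mul$--$\LF$ correspondence is weakly contained in the coarse one. Its equivalence with (1) can therefore be read as a positive answer to von Neumann's problem in the category of correspondences.

The second result includes a converse to Kasparov's absorption theorem \cite{Kasparov}, a basic uniqueness theorem of extension theory.

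\begin{thm}\label{thm:nuc}
For a separable C*-algebra $\A$, the following conditions are equivalent:
\begin{enumerate}
\item $\A$ is nuclear.
\item The pair $(\A,\,\LF\vt\BB(\ell^2))$ has uniqueness.
\end{enumerate}
If $\A$ is unital and $\psi:\A\to 1\otimes\BB(\ell^2)$ is a faithful unital representation of infinite multiplicity, they are also equivalent to:
\begin{enumerate}
\item[(3)] For every unital *-homomorphism $\phi:\A\to M(\Cr\otimes\K)$, the maps $\phi\oplus\psi$ and $\psi$ are approximately unitarily equivalent in norm.
\end{enumerate}
\end{thm}

These theorems rest on a dichotomy in free probability. Let us call a tuple $x=(x_1,\dots,x_n)$ of self-adjoint elements in a tracial von Neumann algebra $\N$ a \emph{semicircular summand} if there are a tracial von Neumann algebra $\Pp$ and self-adjoint elements $y_1,\dots,y_n\in\Pp$ such that $(x_i+y_i)_{i=1}^n$ is a standard free semicircular system in the free product $\N*\Pp$. Put $\mathrm{var}(x)=\sum_i\big(\tau(x_i^2)-\tau(x_i)^2\big)$.

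\begin{thm}\label{thm:dichotomy}
Let $\N$ be a type $II_1$ factor. If $\N$ is injective, then every semicircular summand $x$ in $\N$, of any length, satisfies $\mathrm{var}(x)\le 4$. If $\N$ is not injective, then it contains semicircular summands with arbitrarily large variance.
\end{thm}

We first construct semicircular summands, then treat finite von Neumann algebras, and then reach the general case through the continuous decomposition. The characterizations are deduced in the last two sections.

Let us say what is taken from earlier work. That a semicircular variable can have a free summand which is not semicircular was discovered by Bercovici and Voiculescu \cite{BV}. We need a version in several variables whose hypothesis does not deteriorate with their number. Its proof uses Voiculescu's Fock space model for free cumulants, whose basis vectors correspond to Anshelevich's free Appell polynomials \cite{Anshelevich}. Nonamenability enters through the spectral gap criterion of Connes \cite{Connes} and Haagerup \cite{Haagerup}. The use of row and column decompositions as an obstruction to injectivity goes back to \cite{HaagerupPisier}, \cite{CS} and \cite{Pisier}.

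Other test objects are known. Kirchberg \cite{Kirchberg} showed that $C^*(\mathbb{F}_\infty)$ tests the weak expectation property and that $\BB(\ell^2)$ tests the local lifting property. Neither detects nuclearity, since he also showed that their tensor product has only one C*-norm. Kavruk \cite{Kavruk} found finite dimensional operator systems which do detect nuclearity. We are not aware of an earlier example of an exact C*-algebra which does. In related directions, the preprint \cite{Ulam} uses the same spectral gap criterion and measure equivalence embeddings to characterize nuclearity by Ulam stability, and Hua and White \cite{HuaWhite} obtain a norm version of Theorem \ref{thm:CGNN} for embeddings into $II_1$ factors under the UCT.

\bigskip
\noindent
{\bf Notations:}

\noindent
- We write ucp for unital completely positive, ccp for contractive completely positive, and $\odot$ for the algebraic tensor product. A ccp map into a C*-algebra (resp. a von Neumann algebra) is \emph{nuclear} (resp. \emph{weakly nuclear}) if it is a point-norm (resp. point-weak*) limit of maps which factor through matrix algebras by ccp maps. A linear map on $\A\odot\B$ is \emph{min-continuous} if it is bounded for the minimal C*-norm. Our general reference is \cite{BO}.

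\noindent
- A tracial von Neumann algebra carries a faithful normal tracial state, always denoted by $\tau$. The complex conjugate algebra of $\N$ is $\overline{\N}$.

\noindent
- For a word $w=i_1\cdots i_k$ in the letters $1,\dots,n$, we put $|w|=k$, $w^*=i_k\cdots i_1$ and $x_w=x_{i_1}\cdots x_{i_k}$. The full Fock space $\F$ has an orthonormal basis $(e_w)$ indexed by all words, and $\Omega=e_\emptyset$. The linear span of this basis is $\F_0$, and $\ell_ie_w=e_{iw}$. The operators $\ell_i+\ell_i^*$ form a standard free semicircular system with respect to $\Omega$.

\noindent
- We fix a standard free semicircular system $s_1,s_2,\dots$ in $\Cr$ as follows. Let $g_1,g_2,\dots$ freely generate a subgroup of $\mathbb{F}_2$, and let $q:[0,1]\to[-2,2]$ be the quantile function of the semicircle law. Put $f(e^{it})=q(|t|/\pi)$ for $|t|\le\pi$, and $s_i=f(\lambda_{g_i})$.

\noindent
- We denote by $\rho:\LF\to\LF'$ the normal representation given by $\rho(\lambda_g)\delta_h=\delta_{hg^{-1}}$, and by $\xi_0\in\ell^2\mathbb{F}_2$ the trace vector. Since $f(\bar z)=f(z)$, we have $\rho(s_i)\xi_0=s_i\xi_0$.

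\section{Free summands of semicircular systems}

We recall some facts about free cumulants from \cite{NS}, Lectures 10, 11 and 13. They are the multilinear functionals $\kappa$ determined by
$$\tau(a_1\cdots a_k)=\sum_{\pi\in NC(k)}\kappa_\pi(a_1,\dots,a_k),$$
where $NC(k)$ is the set of noncrossing partitions and the subscript $\pi$ denotes a product over the blocks of $\pi$. Equivalently,
\begin{equation}\label{equ:Mobius}
\kappa(a_1,\dots,a_k)=\sum_{\pi\in NC(k)}\mu(\pi,1_k)\,\tau_\pi(a_1,\dots,a_k),
\end{equation}
where $|\mu(\pi,1_k)|\le 4^k$ and $|NC(k)|\le 4^k$. Mixed cumulants of free variables vanish, so cumulants add under free sums. The cumulants of a standard free semicircular system are given by the function $\gamma$ on words with $\gamma(ii)=1$ for each letter $i$ and $\gamma(w)=0$ otherwise.

For a function $c$ on nonempty words, put
$$\|c\|_k=\Big(\sum_{|w|=k}|c(w)|^2\Big)^{1/2}.$$

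\begin{lem}\label{lem:positivity}
Let $h$ be a function on the nonempty words in $1,\dots,n$. Suppose that $h$ is invariant under cyclic permutations, that $h(w^*)=\overline{h(w)}$ for all $w$, and that $\|h\|_k\le4^{-k}$ for all $k\ge1$.

Then some tracial von Neumann algebra contains self-adjoint elements $y_1,\dots,y_n$ whose free cumulants are given by $c=\gamma-h$.
\end{lem}

\begin{proof}
Define linear maps $Y_i$ on $\F_0$ by
$$Y_ie_v=e_{iv}+\sum_{v=bv'}c(ib)\,e_{v'},$$
where the words $b$ and $v'$ may be empty. Then
\begin{equation}\label{equ:moments}
\langle Y_w\Omega,\Omega\rangle=\sum_{\pi\in NC(|w|)}c_\pi(w).
\end{equation}
Indeed, read $w$ from right to left. Each letter is either put on a stack, or forms a block together with a top portion of the stack, which is then removed. The sequences of choices that end with an empty stack correspond bijectively to the noncrossing partitions.

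Define a sesquilinear form $G$ on $\F_0$, conjugate linear in the first variable, by $G(\Omega,\Omega)=1$ and, recursively for $(u,v)\ne(\emptyset,\emptyset)$,
\begin{equation}\label{equ:G}
G(e_u,e_v)=\sum_{\substack{u=au',\ v=bv'\\ a,b\ne\emptyset}}c(a^*b)\,G(e_{u'},e_{v'}).
\end{equation}
Thus $G(\Omega,\xi)=\langle\xi,\Omega\rangle$ for all $\xi$. Since $c(w^*)=\overline{c(w)}$, the form $G$ is Hermitian, by induction on $|u|+|v|$. The two definitions give
\begin{equation}\label{equ:GY}
G(e_u,Y_ie_v)=\sum_{u=au',\ v=bv'}c(a^*ib)\,G(e_{u'},e_{v'}),
\end{equation}
where now $a$ and $b$ may be empty. (The terms with $a\neq\emptyset$ make up $G(e_u,e_{iv})$.) The right-hand side is Hermitian in $(u,v)$. Hence $Y_i$ is symmetric with respect to $G$.

We next prove that $G$ is positive. For $\xi=\sum_u\xi(u)e_u\in\F_0$, a word $a$ and an integer $p\ge0$, put
$$\xi_a=\sum_u\xi(au)e_u\qquad\text{and}\qquad d_p(\xi)=\sum_{|a|=p}G(\xi_a,\xi_a).$$
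We claim that
\begin{equation}\label{equ:claim}
G(\xi,\xi)=d_0(\xi)\ge\tfrac12\,d_1(\xi)\ge0\qquad(\xi\in\F_0).
\end{equation}
We argue by induction on the largest length $m$ of a word in the support of $\xi$. The case $m=0$ is clear. Let $m\ge1$. By the induction hypothesis, $G$ is positive semidefinite on the span of the words of length less than $m$, and this span contains $\xi_a$ for every $a\ne\emptyset$. Applying (\ref{equ:claim}) to these vectors, we get
$$d_{p+1}(\xi)=\sum_{|a|=p}d_1(\xi_a)\le 2d_p(\xi)\qquad(p\ge1),$$
so that $0\le d_p(\xi)\le2^{p-1}d_1(\xi)$ for $p\ge1$. By (\ref{equ:G}),
$$G(\xi,\xi)=|\xi(\emptyset)|^2+d_1(\xi)-\sum_{a,b\ne\emptyset}h(a^*b)\,G(\xi_a,\xi_b).$$
Apply the Cauchy--Schwarz inequality first to $G(\xi_a,\xi_b)$, and then to the sum over the pairs with $|a|=p$ and $|b|=q$. It follows that the last sum is at most
$$\sum_{p,q\ge1}\|h\|_{p+q}\,\big(d_p(\xi)d_q(\xi)\big)^{1/2}
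\le\frac{d_1(\xi)}{2}\Big(\sum_{p\ge1}\big(\tfrac{\sqrt2}{4}\big)^p\Big)^2\le\frac{d_1(\xi)}{2}$$
in absolute value. This proves (\ref{equ:claim}).

We now have $d_p(\xi)\le2^pG(\xi,\xi)$ for all $p\ge0$. The same estimate, applied to (\ref{equ:GY}), gives
$$|G(\xi,Y_i\xi)|\le\Big(\sum_{p,q\ge0}2^{(p+q)/2}\|c\|_{p+q+1}\Big)G(\xi,\xi),$$
and the series converges. By polarization, $Y_i$ induces a bounded self-adjoint operator $y_i$ on the Hilbert space obtained from $(\F_0,G)$ by separation and completion.

The vector $\Omega$ is cyclic for $y_1,\dots,y_n$, because $Y_w\Omega-e_w$ involves only words shorter than $w$. Its vector state has the moments (\ref{equ:moments}), and so has the cumulants $c$. These moments are invariant under cyclic permutations, since $c$ is and since $NC(k)$ is invariant under rotation. Thus $\Omega$ is a cyclic trace vector for $\{y_1,\dots,y_n\}''$, and it defines a faithful normal tracial state.
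\end{proof}

\begin{prop}\label{prop:summand}
Let $\N$ be a tracial von Neumann algebra, and let $x_1,\dots,x_n\in\N$ be self-adjoint elements such that
\begin{equation}\label{equ:small}
\Big\|\sum_{i=1}^nx_i\otimes\overline{x_i}\Big\|_{\N\otimes_{\min}\overline{\N}}\le2^{-12}.
\end{equation}

Then there are a tracial von Neumann algebra $\Pp$ and self-adjoint elements $y_i\in\Pp$ such that the elements $z_i=x_i+y_i$ form a standard free semicircular system in $\N*\Pp$. Moreover, the trace preserving conditional expectation $E$ onto $\{z_1,\dots,z_n\}''$ maps $\N$ into $C^*(1,z_1,\dots,z_n)$.
\end{prop}

\begin{proof}
Put $T=\sum_ix_i\otimes\overline{x_i}$ and $\delta=2^{-6}$. For $a\in\N$ and $k\ge0$,
$$\sum_{|w|=k}|\tau(ax_w)|^2=(\tau\otimes\overline{\tau})\big((a\otimes\overline a)T^k\big)\le\|a\|^2\delta^{2k}.$$
For $w=i_1\cdots i_k$, let
$$h(w)=\kappa(x_{i_1},\dots,x_{i_k})\qquad\text{and}\qquad h_a(w)=\kappa(a,x_{i_1},\dots,x_{i_k}).$$
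Expand these functions by (\ref{equ:Mobius}). For a fixed partition $\pi$, the term $\tau_\pi$ is a product of moments which depend on disjoint sets of letters of $w$. Its $\ell^2$-norm as a function of $w$ is therefore the product of their $\ell^2$-norms. Hence
\begin{equation}\label{equ:cumulantbound}
\|h\|_k\le16^k\delta^k=4^{-k}\qquad\text{and}\qquad\|h_a\|_k\le16^{k+1}\delta^k\|a\|=16\cdot4^{-k}\|a\|.
\end{equation}
Since $\tau$ is a trace and the $x_i$ are self-adjoint, $h$ has the two symmetries required in Lemma \ref{lem:positivity}. That lemma gives $y_1,\dots,y_n$ with cumulants $\gamma-h$. Then $z_1,\dots,z_n$ have cumulants $\gamma$, which is the first assertion.

For the second, identify $L^2(\{z_1,\dots,z_n\}'')$ with $\F$ so that $z_i=\ell_i+\ell_i^*$. Given a word $v$ and a set $J$ of positions in $v$, let $v_J$ be the corresponding subword. Let $m(v,J)$ be the product of the numbers $\tau(z_u)$, where $u$ runs over the subwords occupying the maximal intervals of positions outside $J$. For $a\in\N$ we have
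$$z_v\Omega=\sum_Jm(v,J)\,e_{v_J}\qquad\text{and}\qquad\tau(az_v)=\sum_Jm(v,J)\,h_a(v_J).$$
In the first formula, $J$ records the letters which are created and never annihilated. In the second, we have sorted the noncrossing partitions according to the block containing $a$, and used the vanishing of mixed cumulants.

Since $\tau(az_v)=\langle z_v\Omega,E(a^*)\Omega\rangle$ and the vectors $z_v\Omega$ span $\F_0$, it follows that $\langle e_w,E(a^*)\Omega\rangle=h_a(w)$ for all $w$. Let $P_k$ be the polynomial in $z_1,\dots,z_n$ for which $P_k\Omega$ is the component of $E(a^*)\Omega$ of degree $k$. Bo\.zejko's form of Haagerup's inequality (see \cite{BS}, Theorem 5.3.4) states that $\|P_k\|\le(k+1)\|P_k\Omega\|$. By (\ref{equ:cumulantbound}), the series $\sum_kP_k$ converges in norm, and its sum is $E(a^*)$.
\end{proof}

\section{Correlations for finite von Neumann algebras}

In an injective finite factor, (\ref{equ:small}) forces $\sum_i\tau(x_i^2)$ to be small. Without injectivity there is no such constraint. This follows from the next result, due to Connes \cite{Connes} for factors and to Haagerup in general (\cite{Haagerup}, Lemma 2.2).

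\begin{lem}\label{lem:Haagerup}
Let $\N$ be a finite von Neumann algebra which is not injective. Then there are a nonzero central projection $p\in\N$ and unitaries $u_1,\dots,u_m\in p\N$ such that $\|\sum_{j=1}^mu_j\otimes\overline{u_j}\|_{\min}<m$.
\end{lem}

\begin{lem}\label{lem:tuple}
Let $\N$ and $p$ be as in Lemma \ref{lem:Haagerup}, and let $R>0$. Then there are self-adjoint elements $x_1,\dots,x_n\in p\N$ which satisfy {\rm(\ref{equ:small})} and $\sum_ix_i^2=R^2p$. For any tracial state on $p\N$, we have $\mathrm{var}(x)>R^2-1$.
\end{lem}

\begin{proof}
Let $v_1,\dots,v_N$ be the $N=m^L$ products of $L$ of the unitaries $u_j$. Then
$$\frac1N\sum_jv_j\otimes\overline{v_j}=\Big(\frac1m\sum_ju_j\otimes\overline{u_j}\Big)^L,$$
and this has norm at most $2^{-12}R^{-2}$ when $L$ is large. Write $v_j=a_j+ib_j$ with $a_j,b_j$ self-adjoint. We have
$$a_j^2+b_j^2=p\qquad\text{and}\qquad a_j\otimes\overline{a_j}+b_j\otimes\overline{b_j}=\mathrm{Re}\,(v_j\otimes\overline{v_j}).$$
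So the $2N$ elements $RN^{-1/2}a_j$ and $RN^{-1/2}b_j$ satisfy the first two conditions. Finally, $\sum_i\tau(x_i)^2\le2^{-12}$ by (\ref{equ:small}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
If $\N$ is not injective, then $p=1$, and we combine Lemma \ref{lem:tuple} with Proposition \ref{prop:summand}.

Suppose that $\N$ is injective and that $z=x+y$ is a standard free semicircular system in $\N*\Pp$. The trace preserving expectation onto $\N$ sends $z_i$ to $x_i+\tau(y_i)=x_i-\tau(x_i)$. Restrict it to $C^*(1,z_1,\dots,z_n)$, represent this algebra on $\F$, and extend by injectivity to a ucp map $\Psi:\BB(\F)\to\N$. Put $t_i=\Psi(\ell_i)$. Then $x_i-\tau(x_i)=t_i+t_i^*$, and $\sum_it_it_i^*\le1$ by the Schwarz inequality. Hence $\mathrm{var}(x)\le4\sum_i\tau(t_it_i^*)\le4$.
\end{proof}

Here is the form in which we will use the dichotomy.

\begin{cor}\label{cor:finite}
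Let $\N$ be a tracial von Neumann algebra which is not injective.

Then there are a normal ucp map $\theta_0:\N\to\LF$ with range in $\Cr$, and self-adjoint elements $x_1,\dots,x_n\in\N$, such that
$$\sum_{i=1}^nx_i^2\le9\qquad\text{and}\qquad\sum_{i=1}^n\tau(\theta_0(x_i)s_i)>8.$$
\end{cor}

\begin{proof}
Take $p$ and $x$ from Lemma \ref{lem:tuple} with $R=3$, and apply Proposition \ref{prop:summand} to $p\N$ with its normalized trace. There is a normal trace preserving embedding $\iota:\{z_1,\dots,z_n\}''\to\LF$ with $\iota(z_i)=s_i$. Put $\theta_0(a)=\iota(E(pa))$. By freeness, and since $\tau(y_i)=-\tau(x_i)$,
$$\sum_i\tau(\theta_0(x_i)s_i)=\sum_i\tau(x_i(x_i+y_i))=\mathrm{var}(x)>8.$$
\end{proof}

\section{Correspondences for general von Neumann algebras}

We now remove the trace. The first lemma collects three standard facts about tensor norms.

\begin{lem}\label{lem:min}
Let $\A$ and $\B$ be C*-algebras.
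\begin{enumerate}
\item[(a)] If $\Mul\subset\BB(\h)$ is a von Neumann algebra and $\theta:\A\to\Mul$ is weakly nuclear, then $a\otimes y\mapsto\theta(a)y$ is min-continuous on $\A\odot\Mul'$.
\item[(b)] A positive functional on $\A\otimes_{\max}\B$ which is dominated by a min-continuous positive functional is min-continuous.
\item[(c)] A representation of $\A\otimes_{\max}\B$ is min-continuous if it is generated by a set of vectors whose vector functionals are min-continuous.
\end{enumerate}
\end{lem}

\begin{proof}
If $\beta:\M_k\to\Mul$ is ccp, then $b\otimes y\mapsto\beta(b)y$ is ccp on $\M_k\otimes\Mul'$. Part (a) follows by composition and passage to the limit. For (b) and (c), let $\mathcal{J}$ be the kernel of $\A\otimes_{\max}\B\to\A\otimes_{\min}\B$. Min-continuity means vanishing on $\mathcal{J}$. This gives (b) at once. It also gives (c), since the vectors annihilated by $\mathcal{J}$ form a closed invariant subspace.
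\end{proof}

For a ccp map $\theta:\A\to\LF$, let $\omega_\theta$ be the positive functional on $\A\otimes_{\max}\LF$ given by
$$\omega_\theta(a\otimes b)=\langle\theta(a)\rho(b)\xi_0,\xi_0\rangle.$$

\begin{thm}\label{thm:general}
Let $\Mul$ be a von Neumann algebra which is not injective, and let $\A$ be a weak* dense C*-subalgebra of $\Mul$.
\begin{enumerate}
\item[(a)] There are commuting normal unital representations $\pi$ of $\Mul$ and $\sigma$ of $\LF$ whose product is not min-continuous on $\A\odot\Cr$.
\item[(b)] There is a ccp map $\theta:\A\to\Cr$ such that $\omega_\theta$ is not min-continuous on $\A\odot\Cr$. In particular, $\theta$ is not weakly nuclear as a map into $\LF$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\widetilde{\Mul}$ be the crossed product of $\Mul$ by the modular group of a faithful normal semifinite weight (see \cite{TakesakiBook}, Chapters X and XII). It is generated by $\Mul$ and a one-parameter unitary group $(u_r)_{r\in\mathbb{R}}$ normalizing $\Mul$, and it has a faithful normal semifinite trace. As the fixed point algebra of the dual action of $\mathbb{R}$, the algebra $\Mul$ is the range of a conditional expectation on $\widetilde{\Mul}$, obtained from an invariant mean. Hence $\widetilde{\Mul}$ is not injective.

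There is a projection $e\in\widetilde{\Mul}$ of finite trace such that $\N=e\widetilde{\Mul}e$ is not injective. Otherwise, represent $\widetilde{\Mul}$ on a Hilbert space $\h_0$. For each $e$ of finite trace, there would be a ccp map $\BB(\h_0)\to e\widetilde{\Mul}e$ sending each $m\in\widetilde{\Mul}$ to $eme$. These projections increase to $1$, so a point-weak* cluster point of the maps would be a conditional expectation onto $\widetilde{\Mul}$.

Let $\theta_0$ and $x_1,\dots,x_n\in\N$ be given by Corollary \ref{cor:finite}, and define a normal ucp map
$$\Theta:\widetilde{\Mul}\to\LF\subset\BB(\ell^2\mathbb{F}_2),\qquad\Theta(m)=\theta_0(eme).$$
Let $\Theta=V^*\pi(\cdot)V$ be its minimal Stinespring dilation, where $\pi$ is a normal unital representation of $\widetilde{\Mul}$ on $\h$. Since $\rho$ commutes with $\Theta$, Arveson's commutant lifting theorem (\cite{Arveson}, Theorem 1.3.1) gives a normal unital representation $\sigma:\LF\to\pi(\widetilde{\Mul})'$ with $\sigma(b)V=V\rho(b)$. For the unit vector $\xi=V\xi_0$,
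\begin{equation}\label{equ:lower}
\Big\langle\sum_{i=1}^n\pi(x_i)\sigma(s_i)\xi,\xi\Big\rangle=\sum_{i=1}^n\tau(\theta_0(x_i)s_i)>8.
\end{equation}

Suppose that the product of $\pi$ and $\sigma$ is min-continuous on $\A\odot\Cr$. Represent $\mathcal{S}=C^*(1,s_1,\dots,s_n)$ faithfully on $\F$ by $s_i=\ell_i+\ell_i^*$. Since $\A\otimes_{\min}\mathcal{S}\subset\A\otimes_{\min}\BB(\F)$, Arveson's extension theorem and a multiplicative domain argument (\cite{BO}, Proposition 3.6.5) give a ccp map $\Psi:\BB(\F)\to\pi(\A)'=\pi(\Mul)'$ which extends $\sigma|_{\mathcal{S}}$. Consider the set
$$X=\Big\{(t_1,\dots,t_n)\in(\pi(\Mul)')^n:\ t_i+t_i^*=\sigma(s_i)\text{ for all }i,\ \ \sum_it_it_i^*\le1\Big\}.$$
It contains $(\Psi(\ell_i))_i$, and it is convex and weak* compact. It is invariant under conjugation by each $\pi(u_r)$, because these unitaries normalize $\pi(\Mul)$ and commute with $\sigma$. By the Markov--Kakutani theorem, $X$ contains a tuple $(t_i)$ which commutes with every $\pi(u_r)$, and hence with $\pi(\widetilde{\Mul})$. In particular each $t_i$ commutes with $\pi(x_i)$, so that
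\begin{align*}
\Big\|\sum_i\pi(x_i)\sigma(s_i)\Big\|&=\Big\|2\,\mathrm{Re}\sum_it_i\pi(x_i)\Big\|\\
&\le2\Big\|\sum_it_it_i^*\Big\|^{1/2}\Big\|\sum_ix_i^2\Big\|^{1/2}\le6.
\end{align*}
This contradicts (\ref{equ:lower}) and proves (a).

For (b), put $\xi^{(r)}=\pi(u_r)\xi$ and $\theta^{(r)}(a)=\Theta(u_r^*au_r)$ for $a\in\A$. Each $\theta^{(r)}$ is a ccp map from $\A$ to $\Cr$, and the vector functional of $\xi^{(r)}$ is $\omega_{\theta^{(r)}}$. The span of the sets $\A u_r$ is weak* dense in $\widetilde{\Mul}$, the vector $\xi_0$ is cyclic for $\rho(\Cr)$, and the dilation is minimal. Therefore the vectors $\xi^{(r)}$ generate $\h$ under $\A\odot\Cr$. By (a) and Lemma \ref{lem:min}(c), some $\omega_{\theta^{(r)}}$ is not min-continuous on $\A\odot\Cr$. The last assertion follows from Lemma \ref{lem:min}(a).
\end{proof}

\section{Injectivity and the free group}

To pass from completely positive maps to *-homomorphisms, we use the following lemma. Direct sums are formed by means of an identification $\ell^2\oplus\ell^2\cong\ell^2$.

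\begin{lem}\label{lem:dilation}
Let $\A$ be a separable C*-algebra, $\Mul$ a von Neumann algebra, and $\B\subset\Mul$ a C*-subalgebra containing $1_\Mul$. Let $\theta:\A\to\B$ be a ccp map which is not weakly nuclear as a map into $\Mul$. Let $\psi:\A\to1\otimes\BB(\ell^2)$ be a faithful nondegenerate representation of infinite multiplicity.

Then there is a *-homomorphism $\phi:\A\to M(\B\otimes\K)\subset\Mul\vt\BB(\ell^2)$, unital if $\A$ is, such that, as maps into $\Mul\vt\BB(\ell^2)$,
\begin{enumerate}
\item[(a)] $\phi\oplus\psi$ and $\psi$ have the same W*-rank, and
\item[(b)] $\phi\oplus\psi$ is not a point-weak* limit of unitary conjugates of $\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply the Stinespring construction for Hilbert modules \cite{Kasparov} to $\theta$, or to its unitization if $\A$ is not unital. We obtain a representation of $\A$ on a countably generated Hilbert $\B$-module $\mathcal{E}$ and a vector $\zeta$ in the unit ball of $\mathcal{E}$ with $\theta(a)=\langle\zeta,a\zeta\rangle_\B$. Add the representation $\psi$ on $\ell^2(\B)$, and use Kasparov's stabilization theorem $\mathcal{E}\oplus\ell^2(\B)\cong\ell^2(\B)$. This gives $\phi:\A\to M(\B\otimes\K)$ with $\theta(a)=\zeta^*\phi(a)\zeta$, where $\zeta$ is now a column in $\ell^2(\B)$.

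If $a\in\A_+$ is nonzero, then the supports of $\psi(a)$ and of $(\phi\oplus\psi)(a)$ both dominate projections equivalent to $1$. So both are equivalent to $1$, and (a) holds.

Since $\BB(\ell^2)$ is semidiscrete, $\psi$ is weakly nuclear. Hence so is every point-weak* limit of its unitary conjugates. But $\theta$ is the composition of $\phi\oplus\psi$ with a normal ccp map into $\Mul$, so $\phi\oplus\psi$ is not weakly nuclear. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inj}]
That (1) implies (2) is the definition of injectivity. That (2) implies (3) follows from the exactness of $\Cr$, which says that its inclusion in $\BB(\ell^2\mathbb{F}_2)$ is nuclear.

We now prove that (3) implies (1). Let $\Mul$ act on $\h_0$, and suppose that it is not injective. Then $\Mul'$ is not injective either. Theorem \ref{thm:general}(a) gives commuting normal unital representations $\pi$ of $\Mul'$ and $\sigma$ of $\LF$ on a Hilbert space $\h$, whose product is not min-continuous on $\Mul'\odot\Cr$.

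Since $\pi$ is contained in a multiple of the identity representation of $\Mul'$, the space $\h$ is spanned by the ranges of the contractions $v:\h_0\to\h$ which satisfy $vy=\pi(y)v$ for all $y\in\Mul'$. For such a $v$, the formula
$$\theta_v(b)=v^*\sigma(b)v+\tau(b)(1-v^*v)$$
defines a ucp map $\Cr\to\Mul$, which is weakly nuclear by (3). By Lemma \ref{lem:min}(a), the functional $y\otimes b\mapsto\langle y\theta_v(b)\eta,\eta\rangle$ is min-continuous for every $\eta\in\h_0$. It dominates the vector functional of $v\eta$. By Lemma \ref{lem:min}(b) and (c), the product of $\pi$ and $\sigma$ is min-continuous on $\Mul'\odot\Cr$, a contradiction.

If $\Mul$ is injective, then it is semidiscrete, so every normal representation $\pi$ of $\Mul$ is weakly nuclear as a map into $\pi(\Mul)''$. Thus (1) implies (4), by Lemma \ref{lem:min}(a). The converse is Theorem \ref{thm:general}(a).

Finally, let $\Mul$ be properly infinite, and let $\phi:\Cr\to\Mul$ be a unital *-homomorphism. Let $q$ be the support of $\phi(a)$, where $a$ is positive and nonzero. Since $\Cr$ is simple \cite{Powers}, the unit of $\Mul$ is subequivalent to a finite direct sum of copies of $q$. Hence $zq$ is infinite for every nonzero central projection $z$. So $q$ is properly infinite, and therefore $q\sim1$. Thus all unital *-homomorphisms $\Cr\to\Mul$ have the same W*-rank, and (1) implies (5) by Theorem \ref{thm:CGNN}. Since $\Mul\cong\Mul\vt\BB(\ell^2)$, Lemma \ref{lem:dilation} with $\A=\Cr$ and $\B=\Mul$ shows that (5) implies (3).
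\end{proof}

\section{Nuclearity and the free group}

If $\A$ is not nuclear, then $\A^{**}$ is not injective \cite{ChoiEffros}, and so Theorem \ref{thm:general} applies to the inclusion $\A\subset\A^{**}$. Throughout this section, $\theta:\A\to\Cr$ denotes the map given by part (b) of that theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It is standard that (1) implies (2) and (3). Suppose that $\A$ is not nuclear. The functional $\omega_\theta$ is bounded on $\A\otimes_{\max}\Cr$ but is not min-continuous, so (2) fails. The map $\theta$ is not weakly nuclear as a map into $\LF$, so it is not nuclear, and (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nuc}]
That (1) implies (2) is a case of Theorem \ref{thm:CGNN}. That (1) implies (3) is Kasparov's absorption theorem (\cite{Kasparov}, Theorem 6), which gives this conclusion for any $\sigma$-unital coefficient algebra when $\A$ is nuclear. If $\A$ is not nuclear, apply Lemma \ref{lem:dilation} to $\theta$ with $\B=\Cr$ and $\Mul=\LF$. The resulting maps $\phi\oplus\psi$ and $\psi$ violate (2), and also (3) when $\A$ is unital.
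\end{proof}

The same map shows that many other C*-algebras detect nuclearity. Recall that exact C*-algebras are locally reflexive (see \cite{BO}, Chapter 9).

\begin{cor}\label{cor:others}
Let $\B$ be a locally reflexive C*-algebra with a tracial state $\tau$ such that $\pi_\tau(\B)''$ contains $\LF$ as a von Neumann subalgebra.

Then a C*-algebra $\A$ is nuclear if and only if $\A\otimes_{\max}\B=\A\otimes_{\min}\B$.
\end{cor}

\begin{proof}
Suppose that the two norms agree and that $\A$ is not nuclear. Put $\N=\pi_\tau(\B)''$, and let $E:\N\to\LF$ be the trace preserving conditional expectation. The positive functional $\omega=\omega_\theta\circ(\mathrm{id}\otimes E)$ on $\A\otimes_{\max}\N$ has norm at most one and is normal in the second variable. By hypothesis, $\omega\circ(\mathrm{id}\otimes\pi_\tau)$ is contractive on $\A\otimes_{\min}\B$.

Let $z\in\A\odot D$, where $D\subset\N$ is a finite dimensional subspace, and view $\N$ as a direct summand of $\B^{**}$. By local reflexivity, there are complete contractions $\beta_\alpha:D\to\B$ such that $\pi_\tau\circ\beta_\alpha$ converges to the inclusion $D\subset\N$ in the point-weak* topology. Hence
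$$|\omega(z)|=\lim_\alpha\big|\omega\big((\mathrm{id}\otimes\pi_\tau\beta_\alpha)(z)\big)\big|\le\|z\|_{\min}.$$
Restricting to $\A\odot\Cr$, we find that $\omega_\theta$ is min-continuous, a contradiction.
\end{proof}

For example, Corollary \ref{cor:others} applies to $\B=C^*_r(\mathbb{Z}\wr\Gamma)$ for every countable exact nonamenable group $\Gamma$, since $L(\mathbb{Z}\wr\Gamma)$ contains $\LF$ by \cite{GL}.

\begin{rem}
We do not know whether every non-nuclear exact C*-algebra detects nuclearity, or whether $\LF$ can be replaced in Theorem \ref{thm:inj}(4) by an arbitrary non-injective factor. Our argument uses the free group in an essential way, through the positivity in Lemma \ref{lem:positivity}.
\end{rem}

\end{document}
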